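\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Elekes-Szab\'o estimates using derivations and Fermat quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A,B,C$ be sets of $N$ real numbers and let $f$ be an irreducible trivariate polynomial. We show that $\{f=0\}$ contains $O(N^{5/3})$ points of $A\times B\times C$, unless a change of variable in each coordinate turns it into a surface defined over the algebraic numbers. The previous bound, due to Solymosi and Zahl, was $O(N^{12/7})$. Under the same hypothesis the Elekes-R\'onyai exponent rises from $3/2$ to $8/5$. One transcendental parameter is enough: for all but countably many angles, two $N$-point sets on lines meeting at that angle determine $\Omega(N^{8/5})$ distances. When $f$ has algebraic coefficients and no infinitesimal symmetry, the bound $O(N^{5/3})$ holds for the points that have a transcendental coordinate.

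The gain comes from a version of the Szemer\'edi-Trotter theorem with exponent $5/4$ in place of $4/3$. To prove it, we differentiate each incidence in two ways, once with a derivation of $\CC$ and once with the Fermat quotient modulo a large prime. Each derivative supplies an extra variable for the polynomial method.
\end{abstract}

\section{Introduction}
If $f$ is a non-zero trivariate polynomial and $A,B,C$ are sets of size $N$, then by the Schwartz-Zippel lemma the surface $Z(f)$ meets $A\times B\times C$ in $O(N^2)$ points. Elekes and Szab\'o \cite{ES}, extending work of Elekes and R\'onyai \cite{ER}, found that very few surfaces come close to this bound.

\begin{defn}\label{defArith}
An irreducible $f\in\CC[x,y,z]$ is \emph{locally equivalent} to a non-zero polynomial $f_0$ if there are injective holomorphic functions $\phi_1,\phi_2,\phi_3$ such that $(\phi_1(x),\phi_2(y),\phi_3(z))$ maps a non-empty Euclidean open subset of $Z(f)$ into $Z(f_0)$. We call $f$ \emph{special} if it omits a variable or is locally equivalent to $x+y+z$. We call $f$ \emph{arithmetic} if it is locally equivalent to a polynomial with coefficients in $\overline\QQ$.
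\end{defn}

Special polynomials are arithmetic. For polynomials that are not special, Elekes and Szab\'o proved a bound of the form $O(N^{2-c})$, and Raz, Sharir, and de Zeeuw \cite{RSZ} obtained $O(N^{11/6})$. The best published estimate over the reals is the following result from \cite{SZ}. Here and below, implicit constants depend only on the degree of the polynomial.

\begin{thm}[Solymosi-Zahl]\label{SZThm}
Let $f\in\CC[x,y,z]$ be irreducible and not special. If $A,B,C\subset\RR$ have size $N$, then $|(A\times B\times C)\cap Z(f)|\lesssim N^{12/7}$.
\end{thm}

An unbalanced form of this theorem gives $|h(A\times B)|\gtrsim N^{3/2}$ whenever $h(x,y)-z$ is not special. The central problem in the area is to find the true exponents. Makhul, Roche-Newton, Warren, and de Zeeuw \cite{MRWZ} showed that $12/7$ cannot be replaced by anything below $3/2$. Pohoata \cite{Po} recently found a non-special example with $|h(A\times A)|\leq N^{2-c}$, which disproves a conjecture of Elekes. Both constructions use polynomials with integer coefficients and sets of algebraic numbers. Our main result improves Theorem \ref{SZThm} for every surface that does not come from number theory in this way.

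\begin{thm}\label{mainThm}
Every irreducible $f\in\CC[x,y,z]$ satisfies at least one of the following.
\begin{itemize}
\item[(A)] Whenever $N\leq M$, the sets $A,B\subset\RR$ have at most $N$ elements, and $C\subset\CC$ has at most $M$ elements,
\begin{equation}\label{mainBd}
|(A\times B\times C)\cap Z(f)|\lesssim N^{10/9}M^{5/9}+M.
\end{equation}
In particular, the bound is $O(N^{5/3})$ when $M=N$.
\item[(B)] $f$ is arithmetic.
\end{itemize}
\end{thm}

Item (B) accounts for only countably many local models. In each degree $d\geq5$ it holds for a set of polynomials of measure zero (see Section \ref{secApp}). Taking $C=h(A\times B)$ gives an estimate of Elekes-R\'onyai type.

\begin{cor}
Let $h\in\CC[x,y]$, and suppose that $h(x,y)-z$ is not arithmetic. Then $|h(A\times B)|\gtrsim N^{8/5}$ for all $A,B\subset\RR$ of size $N$.
\end{cor}

The method also says something about Item (B). An \emph{infinitesimal symmetry} of $f$ is a non-zero holomorphic vector field $\alpha(x)\partial_x+\beta(y)\partial_y+\gamma(z)\partial_z$ that is tangent to an open piece of $Z(f)$. Homogeneous polynomials and translation invariant polynomials have such symmetries.

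\begin{thm}\label{algThm}
Let $f\in\overline\QQ[x,y,z]$ be irreducible and have no infinitesimal symmetry. For $A,B,C$ as in Theorem \ref{mainThm}, all but $O(N^{10/9}M^{5/9}+M)$ points of $(A\times B\times C)\cap Z(f)$ belong to $\overline\QQ^3$.
\end{thm}

These results do not reach the exponent $3/2$. They also do not improve Theorem \ref{SZThm} for algebraic points on surfaces defined over $\overline\QQ$; in particular, they say nothing new about integer polynomials on sets of integers.

Both theorems come from a new incidence estimate. Let $F(u,v)$ be a polynomial in $u,v\in\CC^2$, which we regard as the condition for the point $u$ to lie on the curve with parameter $v$. Its rotational curvature is
\[
J=\det\begin{pmatrix}0&F_{v_1}&F_{v_2}\\ F_{u_1}&F_{u_1v_1}&F_{u_1v_2}\\ F_{u_2}&F_{u_2v_1}&F_{u_2v_2}\end{pmatrix}.
\]
The condition $J\neq0$ says that the tangent direction at $u$ turns as we move through the curves containing $u$. We define what it means for $F$ to be arithmetic as in Definition \ref{defArith}, using one change of variables for $u$ and one for $v$.

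\begin{thm}\label{incThm}
Every irreducible $F\in\CC[u_1,u_2,v_1,v_2]$ satisfies at least one of the following.
\begin{itemize}
\item[(A)] If $P,\Gamma\subset\CC^2$ have size $n$, then there are $O(n^{5/4})$ pairs in $P\times\Gamma$ at which $F=0$ and $J\neq0$.
\item[(B)] $F$ is arithmetic.
\end{itemize}
\end{thm}

Item (B) cannot be dropped, since $n$ points and $n$ lines can have $\Omega(n^{4/3})$ incidences.

The idea of the proof is as follows. A derivation $\delta$ of $\CC$ turns each incidence $F(a,b)=0$ into a linear relation between $\delta a$ and $\delta b$. This produces a function on the set of incidences that is a polynomial of bounded degree when either $a$ or $b$ is fixed. Modulo a large prime $p$, the Fermat quotient $(t-t^p)/p$ produces a second such function, of degree $O(p)$. We adjoin both to the three coordinates on $Z(F)$, and run the polynomial method in five variables, with vanishing to order about $p$.

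Several ingredients are borrowed. The passage from grids to point-curve incidences is that of \cite{SSS,RSZ}, and the restriction to proximate pairs is due to Solymosi and Zahl \cite{SZ}. High-order vanishing in characteristic $p$ is the basis of Stepanov's method. Buium \cite{Bu} used the Fermat quotient as a derivation in Diophantine geometry. The connection that appears in Section \ref{secFermat} is an explicit case of a construction of Ogus and Vologodsky \cite{OV}, whose theory Langer \cite{La} applied to Hirzebruch-type inequalities for line arrangements. Section \ref{secDer} adapts the ruled surface arguments of Guth and Katz \cite{GK}. Lewko \cite{Le} and Miao and Xie \cite{MX} recently gave different algebraic proofs of the Szemer\'edi-Trotter theorem. Finally, Alon, Buci\'c, and Sauermann \cite{ABS} proved much stronger incidence bounds for typical norms, where infinitely many generic parameters are available.

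\subsection{Applications to combinatorial geometry}\label{appSec}
Each of the following statements covers all but countably many configurations, up to similarity. The proofs are in Section \ref{secApp}.

\paragraph{Distances between two lines.} Suppose that two lines in the plane meet at an angle with transcendental cosine. Then $n$ points on the first line and $n$ points on the second determine $\Omega(n^{8/5})$ distinct distances between them. This is Purdy's problem. For lines that are neither parallel nor orthogonal, the exponent $4/3$ was obtained in \cite{SSS}, and $3/2$ in \cite{SZ}.

\paragraph{Distances to the vertices of a triangle.} Suppose that two sides of a non-degenerate triangle have transcendental ratio. Then there are $\Omega(n^{3/5})$ distinct distances from its vertices to any $n$ points in the plane. The earlier exponents, valid for every triangle, were $6/11$ \cite{SS} and $7/12$ \cite{SZ}.

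\paragraph{Repeated distances on the sphere.} A transcendental distance occurs $O(n^{5/4})$ times among $n$ points on the unit sphere in $\RR^3$. For an arbitrary distance the bound is $O(n^{4/3})$ \cite{CEGSW}, and this is attained by the distance $\sqrt2$ \cite{EHP}.

\section{Counting leaves with Fermat quotients}\label{secFermat}
In this section and the next, $F$ is an irreducible polynomial of degree $d$ in the variables $w=(w_1,w_2,w_3,w_4)=(u_1,u_2,v_1,v_2)$, and $\eps>0$ is sufficiently small in terms of $d$. Write $F_i=\partial F/\partial w_i$, $F_u=(F_1,F_2)$, $F_v=(F_3,F_4)$, and
\[
H=F_1F_2F_3F_4J,\qquad W=Z(F)\setminus Z(H),\qquad \cO=\CC[w,H^{-1}]/(F).
\]
The functions $w_1,w_2,w_3$ are local coordinates at every point of $W$. Let $\partial_1,\partial_2,\partial_3$ be the corresponding derivations of $\cO$, and put
\[
X=F_4\frac{\partial}{\partial v_1}-F_3\frac{\partial}{\partial v_2},\qquad
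Y=F_2\frac{\partial}{\partial u_1}-F_1\frac{\partial}{\partial u_2}.
\]
These vector fields are tangent to $W$. Expanding the determinant gives
\begin{equation}\label{Jformula}
J=F_1\,XF_2-F_2\,XF_1=F_3\,YF_4-F_4\,YF_3.
\end{equation}
The form $F_1du_1+F_2du_2$ vanishes on $X$ and $Y$, and takes the value $J$ on $[X,Y]$. It follows that $X,Y,[X,Y]$ span the same $\cO$-module as $\partial_1,\partial_2,\partial_3$.

\begin{defn}
A \emph{$u$-leaf} is an irreducible component of a fiber of $u\colon W\to\CC^2$, and a \emph{$v$-leaf} is defined in the same way. A finite non-empty set $E\subset W$ is \emph{$k$-rich} if every leaf that meets $E$ contains at least $k$ points of $E$.
\end{defn}

The $u$-leaves are disjoint smooth curves tangent to $X$, and the $v$-leaves are disjoint smooth curves tangent to $Y$. We will use two simple facts about them.

\emph{Pruning.} Suppose $E_0\subset W$ is finite and non-empty, with $|u(E_0)|,|v(E_0)|\leq n$. At most $2dn$ leaves meet $E_0$. Repeatedly delete all points on a leaf that has fewer than $|E_0|/(2dn)$ of them. What remains is a $k$-rich set with $k=\lceil|E_0|/(2dn)\rceil$.

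\emph{Counting zeros.} Each leaf is an open subset of an irreducible plane curve of degree at most $d$. By B\'ezout's theorem, a polynomial of degree $\Delta$ in $w$ and $H^{-1}$ either vanishes on the leaf or has $O(\Delta)$ zeros there, counted with multiplicity.

Our first lemma says that vanishing on a rich set improves itself. We need it in three different rings, so we state it abstractly. Let $\cA$ be a commutative algebra over a field of characteristic $p$, where we put $p=\infty$ in characteristic zero. Suppose that $\cA$ has an increasing filtration by subspaces, which we call degree. Let $X,Y$ be derivations that raise degrees by at most $\lambda$, let $K=[X,Y]$, and suppose that $\fg=\cA X+\cA Y+\cA K$ is closed under brackets. Let $E$ be a set of points, that is, homomorphisms from $\cA$ to the ground field. We write $\ord Q\geq m$ if $V_1\cdots V_rQ$ vanishes on $E$ for all $0\leq r<m$ and all $V_1,\ldots,V_r\in\fg$.

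\begin{lem}\label{selfImprove}
Let $\kappa\geq32\lambda$, and suppose that the following holds for $V=X$ and for $V=Y$.
\begin{itemize}
\item[$(*)$] If $1\leq j<p$, $\deg Q<j\kappa$, and $V^iQ$ vanishes on $E$ for all $i<j$, then $V^iQ$ vanishes on $E$ for all $i$.
\end{itemize}
If $1\leq m<p$, $\deg Q<m\kappa/8$, and $\ord Q\geq m$, then $\ord Q\geq m+1$.
\end{lem}

\begin{proof}
Put $j=\lceil m/4\rceil$. Suppose that $\deg Q'\leq\deg Q+2m\lambda$ and $\ord Q'\geq m'$, where $j\leq m'\leq m$. We claim that for $V\in\{X,Y\}$,
\begin{equation}\label{oneBlock}
\ord V^iQ'\geq m'-(j-1)\quad\text{for all }i.
\end{equation}
Let $\Omega$ be a word of length at most $m'-j$ in $X,Y,K$. Then $\deg\Omega Q'\leq\deg Q+4m\lambda<j\kappa$, and $V^i\Omega Q'$ vanishes on $E$ for $i<j$. By $(*)$ it vanishes for all $i$. Since $[V,\fg]\subset\fg$, each operator $\Omega V^i$ is an $\cA$-linear combination of operators $V^{i'}\Omega'$, where $\Omega'$ is a word no longer than $\Omega$. This proves \eqref{oneBlock}.

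As $m\geq4j-3$, we can apply \eqref{oneBlock} four times. We find that
\begin{equation}\label{fourBlocks}
X^{i_1}Y^{i_2}X^{i_3}Y^{i_4}Q\ \text{ vanishes on $E$ whenever }\ i_1+i_2+i_3+i_4\leq2m.
\end{equation}
Let $\mathcal D_r$ be the $\cA$-span of the words of length at most $r$ in $X,Y$. Then $\mathcal D_r\mathcal D_s\subset\mathcal D_{r+s}$ and $\fg\subset\mathcal D_2$. In the associated graded ring, $\cA$ is central. So is the degree two element $K$, because $[X,K]$ and $[Y,K]$ lie in $\mathcal D_2$. Hence the part of degree $r$ is spanned over $\cA$ by the monomials $X^aY^bK^c$ with $a+b+2c=r$, and in this ring
\[
c!\,K^c=\sum_{i=0}^c(-1)^i\binom ci Y^iX^cY^{c-i}.
\]
If $r\leq2m$ then $c\leq m<p$, so $c!$ is invertible. By induction on $r$, the words in \eqref{fourBlocks} span $\mathcal D_{2m}$. Every product of at most $m$ elements of $\fg$ lies in $\mathcal D_{2m}$, and the lemma follows.
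\end{proof}

In characteristic zero we can iterate the lemma starting from $m=1$. Thus an element of degree less than $\kappa/8$ that vanishes on $E$ vanishes there to infinite order. For $\cA=\cO$ and a $k$-rich set $E$, we may take $\lambda=O(1)$ and $\kappa\gtrsim k$ by counting zeros. This gives the following statement, which is trivial if $\eps k<1$.

\begin{cor}\label{noLowDegree}
No non-zero polynomial in $w_1,w_2,w_3$ of degree at most $\eps k$ vanishes on a $k$-rich set.
\end{cor}

We now come to the main estimate. Call a function $\mu\colon E\to\CC$ \emph{leafwise polynomial} if for each leaf $\ell$, it agrees on $E\cap\ell$ with some $\mu_\ell\in\CC[w]$ of degree at most $d$.

\begin{prop}\label{dimBound}
Let $g,k$ be integers with $1\leq g\leq\eps k$. Let $E$ be $k$-rich and let $\mu$ be leafwise polynomial. Let $r$ be the dimension of the space of functions on $E$ of the form $R(w_1,w_2,w_3,\mu)$, where $R$ is a polynomial of degree at most $g$. Then
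\[
gr\leq dk\,|u(E)|.
\]
\end{prop}

\begin{proof}
\emph{Step 1: Reduction modulo $p$.} Choose a set $\mathcal M$ of $r$ monomials in $w_1,w_2,w_3,T$, of degree at most $g$, that become linearly independent on $E$ when $T=\mu$. Fix a non-zero $r\times r$ minor of the matrix of their values. From now on we only consider leaves that meet $E$. Each such leaf $\ell$ is defined by an irreducible factor $h_\ell$ of $F(a,\cdot)$ or of $F(\cdot,b)$.

Let $\Lambda\subset\CC$ be a finitely generated ring that contains the coordinates of the points of $E$ and the coefficients of $F$, the $\mu_\ell$, the $h_\ell$, and their cofactors. We invert the chosen minor, the values $H(e)$ for $e\in E$, and the non-zero differences of coordinates of points of $E$. By Noether's theorem \cite[Chapter V, Theorem 2A]{Sch}, after we invert finitely many more elements, each $h_\ell$ stays absolutely irreducible under every homomorphism from $\Lambda$ to a field.

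Cassels \cite{Ca} proved that a finitely generated subring of $\CC$ embeds in the $p$-adic integers $\ZZ_p$ for infinitely many primes $p$. Fix such an embedding with $p>\max(g,2)$, and put $\cO_p=\FF_p[w,H^{-1}]/(F)$. Modulo $p$, the points of $E$ remain distinct, $\mathcal M$ remains independent on $E$, and the leaves remain smooth irreducible curves. In particular we can still count zeros on them, with constants independent of $p$.

\emph{Step 2: The Fermat quotient of an incidence.} Write $w^p=(w_1^p,\ldots,w_4^p)$, and define
\[
q(t)=\frac{t-t^p}{p}\quad(t\in\ZZ_p),\qquad \Phi(w)=\frac{F(w^p)-F(w)^p}{p}\in\ZZ_p[w].
\]
For $e\in E$, expand the equation $F(e^p+pq(e))=0$ modulo $p^2$. This gives
\begin{equation}\label{fermat}
\Phi(e)+\sum_{i=1}^4F_i(e)^pq(e_i)\equiv0\pmod p.
\end{equation}
Differentiating the definition of $\Phi$ gives
\begin{equation}\label{dPhi}
\partial\Phi/\partial w_i=F_i^pw_i^{p-1}\quad\text{in }\cO_p.
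\end{equation}
For the rest of the proof we work modulo $p$. To each leaf we attach a polynomial of degree at most $dp$:
\[
\nu_\ell=\begin{cases}F_1^p\,q(a_1)+F_2^p\,q(a_2)&\text{if $\ell$ is a $u$-leaf with $u=a$},\\
-\Phi-F_3^p\,q(b_1)-F_4^p\,q(b_2)&\text{if $\ell$ is a $v$-leaf with $v=b$}.\end{cases}
\]
By \eqref{fermat}, the polynomials attached to the two leaves through $e\in E$ have the same value at $e$. Call it $\nu(e)$. Consider the closed form
\[
\omega=-F_1^pu_1^{p-1}du_1-F_2^pu_2^{p-1}du_2.
\]
We have $d\nu_\ell=\omega$ along $\ell$. On a $u$-leaf both sides vanish, and on a $v$-leaf this is \eqref{dPhi}.

\emph{Step 3: Two new variables.} Let $\cA=\cO_p[T,U]$. We filter $\cA$ by giving weight $1$ to the $w_i$ and to $H^{-1}$, and weight $dp$ to $T$ and $U$. Regard $e\in E$ as a point of $\cA$ by setting $T=\mu(e)$ and $U=\nu(e)$. Extend each derivation $V$ of $\cO_p$ to $\cA$ by
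\[
VT=0,\qquad VU=\omega(V).
\]
This extension is $\cO_p$-linear in $V$, and it respects brackets because $\omega$ is closed. So the $\partial_i$ still commute, and they span $\fg$. The derivations $X,Y,\partial_i$ raise degrees by $O(1)$.

We restrict an element of $\cA$ to a leaf $\ell$ by substituting $T=\mu_\ell^p$ and $U=\nu_\ell$. This does not increase the degree. It preserves values on $E\cap\ell$, since $\mu(e)^p=\mu(e)$. By Step 2, it commutes with whichever of $X,Y$ is tangent to $\ell$. Counting zeros now shows that $(*)$ holds with $\kappa\gtrsim k$. Since $k\geq1/\eps$, Lemma \ref{selfImprove} applies.

The operator $\partial_1^p$ is a derivation of $\cA$. It kills $w_1,w_2,w_3$ and $T$, and it kills $w_4$ because $F_4$ is a unit. By Wilson's theorem, $\partial_1^pU=-F_1^p\,(p-1)!=F_1^p$. Therefore
\begin{equation}\label{pCurv}
\partial_1^p=F_1^p\,\frac{\partial}{\partial U}.
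\end{equation}

\emph{Step 4: The auxiliary polynomial.} Suppose that $gr>dk|u(E)|$, and put $m=(p-1)/2$. Let $\mathcal Q$ be the space of polynomials
\[
Q=\sum_{\beta\in\{0,\ldots,p-1\}^3}\ \sum_{i=0}^{g-1}w_1^{\beta_1}w_2^{\beta_2}w_3^{\beta_3}\,U^i\,R_{\beta,i}(w_1^p,w_2^p,w_3^p,T),\qquad R_{\beta,i}\in\operatorname{span}_{\FF_p}\mathcal M.
\]
It has dimension $p^3gr$. If $Q\in\mathcal Q$ and $|\beta|\leq3p$, then $\partial^\beta Q$ has degree $O(gp)=O(\eps mk)$.

There are at most $d|u(E)|$ $u$-leaves. Select $k$ points of $E$ on each, and require $\partial^\beta Q$ to vanish at the selected points for all $|\beta|<2m$. These are at most $p^3dk|u(E)|$ linear conditions, so some non-zero $Q\in\mathcal Q$ satisfies them. For $|\beta|<m$, the restriction of $\partial^\beta Q$ to a $u$-leaf has $k$ zeros of multiplicity at least $m$, so it vanishes identically. Thus $\ord Q\geq m$.

Among the non-zero $Q\in\mathcal Q$ with $\ord Q\geq m$, take one of least degree in $U$. Lemma \ref{selfImprove} and induction on $|\beta|$ give
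\begin{equation}\label{allDerivs}
\ord\partial^\beta Q\geq m\quad\text{for all }|\beta|\leq3p.
\end{equation}
By \eqref{pCurv}, $\ord(\partial Q/\partial U)\geq m$. Since $\partial Q/\partial U\in\mathcal Q$, minimality forces $\partial Q/\partial U=0$. As $g<p$, the polynomial $Q$ does not involve $U$. Now choose $\beta$ with $R_{\beta,0}\neq0$ and $|\beta|$ as large as possible. Then
\[
\partial^\beta Q=\beta!\,R_{\beta,0}(w_1^p,w_2^p,w_3^p,T),
\]
and this vanishes on $E$ by \eqref{allDerivs}. The points of $E$ have coordinates in $\FF_p$, so $R_{\beta,0}(w_1,w_2,w_3,\mu)$ vanishes on $E$. This contradicts the independence of $\mathcal M$.
\end{proof}

Take $\mu=0$ and $g=\lfloor\eps k\rfloor$. Corollary \ref{noLowDegree} gives $r\gtrsim g^3$, and we recover the Szemer\'edi-Trotter bound in the following form. The second inequality follows by exchanging $u$ and $v$.

\begin{cor}\label{ST}
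If $E$ is $k$-rich, then $|u(E)|\gtrsim k^3$ and $|v(E)|\gtrsim k^3$.
\end{cor}

\section{From derivations to point-curve incidences}\label{secDer}
A \emph{derivation} of $\CC$ is an additive map $\delta\colon\CC\to\CC$ that obeys the Leibniz rule. Derivations vanish on $\overline\QQ$, and their values on a transcendence basis can be prescribed freely. We write $F^\delta$ for the result of applying $\delta$ to the coefficients of $F$.

The next definition and lemma concern an irreducible polynomial $f$ whose variables are divided into blocks, where the variables in each block are algebraically independent on $Z(f)$. We will use them with the blocks $u,v$ and with the blocks $x,y,z$.

\begin{defn}
Let $L$ be an algebraic closure of the function field of $Z(f)$. A \emph{lift} of $\delta$ is a derivation $D$ of $L$ that extends $\delta$, such that for each block $x$, the components of $Dx$ are algebraic over $\CC(x)$.
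\end{defn}

\begin{lem}\label{liftArith}
If every derivation of $\CC$ has a lift, then $f$ is arithmetic.
\end{lem}

\begin{proof}
Let $\tau=(\tau_1,\ldots,\tau_s)$ be a transcendence basis for the field generated by the coefficients of $f$, and extend it to a transcendence basis of $\CC$. Let $\delta_i$ send $\tau_i$ to $1$ and the other basis elements to $0$, and let $D_i$ be a lift of $\delta_i$. There is a field $k_0$, generated by finitely many basis elements outside $\tau$, such that $D_ix$ is algebraic over $k_0(\tau,x)$ for each $i$ and each block $x$. Choose a point $P\in Z(f)$ that is generic over $k_1=\overline{k_0(\tau)}$. Identifying the coordinate functions with the coordinates of $P$, we may regard the components of $D_ix$ as complex numbers that are algebraic over $k_0(\tau,P_x)$. Here $P_x$ is the $x$-block of $P$.

The entries of $(\tau,P_x)$ are algebraically independent over $k_0$. By the implicit function theorem, each of these complex numbers is the value at $(\tau,P_x)$ of a holomorphic germ that is algebraic over $k_0(t,x)$. These germs form a vector field $\xi_i$ whose components in each block depend only on $t$ and that block. In the same way, the coefficients of $f$ extend to germs that are algebraic over $\QQ(t)$. This gives polynomials $f_t$ with $f_\tau=f$, and $\partial f_t/\partial t_i=f^{\delta_i}$ at $t=\tau$. Applying $D_i$ to the equation $f=0$ shows that
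\[
\partial f_t/\partial t_i+\xi_i\cdot\nabla f_t=0
\]
at $(\tau,P)$. The left side is an algebraic function over $k_0$, and $(\tau,P)$ is a generic point of the manifold $\{f_t=0\}$ over $k_0$. So the identity holds near $(\tau,P)$ on this manifold.

Choose $\tau'\in\overline\QQ^s$ close to $\tau$. Then $f_{\tau'}$ is non-zero and has algebraic coefficients. The time one flow of $\sum_i(\tau_i'-\tau_i)(\partial/\partial t_i+\xi_i)$ acts separately on the blocks, and maps a neighborhood of $P$ in $Z(f)$ into $Z(f_{\tau'})$.
\end{proof}

We return to $F$. A lift of $\delta$ gives a solution $\xi=Du$, $\eta=Dv$ of the equation in the next lemma, with $\Psi=F^\delta$.

\begin{lem}\label{algebraic}
Let $(a,b)\in W$, and let $\Psi\in\CC[w]$ have degree at most $d$. Suppose that $\xi(u)$ and $\eta(v)$ are holomorphic germs at $a$ and $b$, with values in $\CC^2$, and that
\begin{equation}\label{flexEq}
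\Psi+F_u\cdot\xi(u)+F_v\cdot\eta(v)=0
\end{equation}
on $W$ near $(a,b)$. Then each $\xi_i$ satisfies a non-trivial polynomial equation $\Pi(u,\xi_i)=0$ of degree $O(1)$, and likewise for each $\eta_i$. For a given $\Psi$, the solution is determined by the $2$-jet of $\xi$ at $a$.
\end{lem}

\begin{proof}
Apply $Y$ to \eqref{flexEq}. We have $Y\eta=0$, and by \eqref{Jformula} the vectors $F_v$ and $YF_v$ are independent. So we can solve for $\eta(v)$ as an affine function of the $1$-jet of $\xi$ at $u$, with coefficients in $\cO$ of degree $O(1)$. Differentiating once more expresses the $1$-jet of $\eta$ at $v$ through the $2$-jet of $\xi$ at $u$. Symmetrically, $\xi(u)$ can be expressed through the $1$-jet of $\eta$ at $v$. Consequently, on the germ at $(a,b)$ of the surface
\[
\{(u,v)\colon F(a,v)=F(u,v)=0\},
\]
$\xi(u)$ agrees with a rational function of $(u,v)$ of degree $O(1)$, which is determined by $\Psi$ and the $2$-jet of $\xi$ at $a$.

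This surface is parametrized by $(u_1,v_1)$. At $u=a$ the slope $\partial u_2/\partial u_1=-F_1/F_2$ varies with $v_1$, by \eqref{Jformula}. Hence the projection of the germ to the $u$-plane contains an open set. Over that set, $\xi$ is determined, and the graph of $\xi_i$ lies in the image of a surface of degree $O(1)$ under a rational map of degree $O(1)$. This proves the claims about $\xi$. By symmetry the $\eta_i$ also satisfy equations of degree $O(1)$, and we have seen that $\xi$ determines $\eta$.
\end{proof}

\begin{prop}\label{dichotomy}
Let $E\subset W$ be $k$-rich, and let $\delta$ be a derivation of $\CC$. At least one of the following holds.
\begin{itemize}
\item[(i)] $|u(E)|\gtrsim k^4$.
\item[(ii)] There are a lift $D$ of $\delta$, a $k/2$-rich set $E'\subset E$, and irreducible polynomials $\Pi_1,\ldots,\Pi_4$ of degree $O(1)$, such that for $i=1,2$ and all $(a,b)\in E'$,
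\[
\Pi_i(u,Du_i)=0,\quad\Pi_i(a,\delta a_i)=0,\qquad\Pi_{i+2}(v,Dv_i)=0,\quad\Pi_{i+2}(b,\delta b_i)=0.
\]
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $k$ is an integer and that $g=\lfloor\eps k\rfloor\geq1$. Applying $\delta$ to $F(a,b)=0$ shows that the two formulas
\[
\mu(a,b)=F_u(a,b)\cdot\delta a=-F^\delta(a,b)-F_v(a,b)\cdot\delta b
\]
define the same function on $E$. It is leafwise polynomial, with $\mu_\ell=F_u\cdot\delta a$ on a $u$-leaf and $\mu_\ell=-F^\delta-F_v\cdot\delta b$ on a $v$-leaf. If no non-zero polynomial $R(w_1,w_2,w_3,T)$ of degree at most $g$ vanishes on the graph of $\mu$, then Proposition \ref{dimBound} applies with $r=\binom{g+4}4$, and (i) holds.

Otherwise, take such an $R$ of least degree. It involves $T$ by Corollary \ref{noLowDegree}. By minimality, $R_T=\partial R/\partial T$ does not vanish on the whole graph of $\mu$. The variety
\[
\{(w,T)\in W\times\CC\colon R=0,\ R_T\neq0\}
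\]
maps to $W$ by a local biholomorphism, so its connected components are smooth and irreducible. Let $\widetilde W$ be a component that meets the graph of $\mu$, and put $E'=\{e\in E\colon(e,\mu(e))\in\widetilde W\}$.

Let $\ell$ be a leaf that meets $E'$. By counting zeros, $R$ vanishes on the graph of $\mu_\ell$ over $\ell$, and $R_T$ has $O(g)$ zeros on this graph. Removing these zeros leaves a connected curve $\tilde\ell$, which must lie in $\widetilde W$. In particular, $E'$ is $k/2$-rich.

Let $\cA$ be the coordinate ring of $\widetilde W$. Give weight $1$ to $w_i,H^{-1},T$ and weight $g$ to $R_T^{-1}$. The fields $X,Y$ extend to $\cA$ by implicit differentiation of $R=0$. They raise degrees by $\lambda=O(g)$, and each is tangent to the curves $\tilde\ell$ of the corresponding type. Clearing denominators shows that an element of degree $\Delta$ either vanishes on $\tilde\ell$ or has $O(\Delta)$ zeros there. So $(*)$ holds for the graph of $\mu$ over $E'$, with $\kappa\gtrsim k$. Since $\eps$ is small, Lemma \ref{selfImprove} applies. An element of $\cA$ of degree $O(g)$ that vanishes on this graph therefore vanishes to infinite order, and so is zero.

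By \eqref{Jformula}, the linear systems
\[
F_u\cdot\xi=T,\quad(XF_u)\cdot\xi=XT,\qquad\quad F_v\cdot\eta=-T-F^\delta,\quad(YF_v)\cdot\eta=-Y(T+F^\delta)
\]
have unique solutions $\xi,\eta\in\cA^2$, and these have degree $O(g)$. If $\ell$ is a $u$-leaf with $u=a$ that meets $E'$, then $T=F_u\cdot\delta a$ on $\tilde\ell$, so $\xi$ is equal to the constant $\delta a$ there. Hence $X\xi$ vanishes on the graph of $\mu$ over $E'$, and so $X\xi=0$. In the same way, $\eta=\delta b$ over the $v$-leaves, and $Y\eta=0$.

Locally, then, $\xi$ is a function of $u$ and $\eta$ is a function of $v$, and they satisfy \eqref{flexEq} with $\Psi=F^\delta$. Lemma \ref{algebraic} gives equations $\Pi_i(u,\xi_i)=0$ and $\Pi_{i+2}(v,\eta_i)=0$. Since $\widetilde W$ is irreducible, they hold on all of $\widetilde W$, and we may take the polynomials to be irreducible. Evaluating over $E'$ gives the stated equations for $\delta a$ and $\delta b$. Finally, embed the function field of $\widetilde W$ in $L$. Equation \eqref{flexEq} is exactly the condition for $\delta$ to extend to a derivation $D$ of $L$ with $Du=\xi$ and $Dv=\eta$, and this $D$ is a lift.
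\end{proof}

The exponent in (i) is best possible. Let $F=u_2-u_1v_1-v_2$, and let $\delta\tau=1$. Take $u_1,v_1$ of the form $i+j\tau$ with $1\leq i,j\leq s$, and $u_2,v_2$ of the form $i+j\tau+l\tau^2$ with $1\leq i,j,l\leq4s^2$. Pruning gives a $k$-rich set with $k\gtrsim s^2$ and $|u(E)|\lesssim s^8$. Item (ii) fails for large $s$. Indeed, along a $v$-leaf the pairs $(a_1,\delta a_1)$ lie in a linear image of an $s\times s$ grid, and a curve of bounded degree contains only $O(s)$ of them.

\begin{proof}[Proof of Theorem \ref{incThm}]
Suppose there are $I>0$ pairs with $F=0$ and $J\neq0$. Both $F_u$ and $F_v$ are non-zero at these pairs, so after generic linear changes of $u$ and of $v$ they all lie in $W$. Pruning gives a $k$-rich set with $k\gtrsim I/n$. If $F$ is not arithmetic, then by Lemma \ref{liftArith} some derivation has no lift. Proposition \ref{dichotomy} then gives $k^4\lesssim n$, so $I\lesssim n^{5/4}$.
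\end{proof}

\section{From proximate pairs to Elekes-Szab\'o bounds}
Throughout this section $f\in\CC[x,y,z]$ is irreducible and not special, and $A,B,C,N,M$ are as in Theorem \ref{mainThm}. Let
\[
\mathcal V=\{(x,x',y,y',z)\colon f(x,y,z)=f(x',y',z)=0\}.
\]
This is the variety of pairs $(P,P')$ of points of $Z(f)$ with the same last coordinate. It has $O(1)$ irreducible components, all of dimension three. Put $u=(x,x')$ and $v=(y,y')$.

\begin{lem}\label{curved}
The image of each component of $\mathcal V$ under $(u,v)$ is Zariski dense in $Z(F)$, for an irreducible polynomial $F$ of degree $O(1)$. The associated polynomial $H$ does not vanish identically on $Z(F)$.
\end{lem}

\begin{proof}
The two projections $\mathcal V\to Z(f)$ have fibers of dimension at most one, so both are dominant on each component. Hence at a generic point $(P,P')$ of a component, all partial derivatives of $f$ are non-zero at $P$ and at $P'$. Write $Z(f)$ as $z=\phi(x,y)$ near $P$, and as $z=\psi(x',y')$ near $P'$. Locally, the image is the hypersurface $\phi-\psi=0$. This gives $F$, and shows that its four partial derivatives are generically non-zero on $Z(F)$.

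Multiplying a defining function by a unit multiplies $J$, on the hypersurface, by the cube of that unit. So we may compute $J$ from $\phi-\psi$. If it vanishes identically, then
\[
\frac{\phi_{xy}}{\phi_x\phi_y}=\frac{\psi_{x'y'}}{\psi_{x'}\psi_{y'}}\quad\text{whenever }\phi(x,y)=\psi(x',y').
\]
The left side then has the form $\theta(\phi)$. Choose $\chi$ with $\chi''=-\theta\chi'$ and $\chi'\neq0$. We get $(\chi\circ\phi)_{xy}=0$, so $\chi(z)=\alpha(x)+\beta(y)$ on an open subset of $Z(f)$, with $\alpha',\beta'\neq0$. This is impossible, since $f$ is not special.
\end{proof}

The next lemma is the proximity argument of \cite[Section 2]{SZ}, adjusted so that the pairs avoid $Z(H)$.

\begin{lem}\label{proximity}
Let $G\subset(A\times B\times C)\cap Z(f)$. Either $|G|\lesssim M$, or for one of the polynomials $F$ from Lemma \ref{curved} there is a set $E_0\subset W\cap(A^2\times B^2)$ with
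\[
|E_0|\gtrsim|G|,\qquad|u(E_0)|,\ |v(E_0)|\lesssim N^2M/|G|.
\]
For each $(a,a',b,b')\in E_0$ there is a point $(a,b,c)\in G$ at which $f_z\neq0$.
\end{lem}

\begin{proof}
Call a pair $(P,P')\in\mathcal V$ \emph{bad} if it lies on a component whose polynomial $H$ vanishes at the pair. By Lemma \ref{curved}, the bad pairs form a variety of dimension at most two and degree $O(1)$. So outside a curve of degree $O(1)$, each $P\in Z(f)$ has $f_z(P)\neq0$ and has fewer than $s$ bad partners, where $s=O(1)$. This curve contains $O(M)$ points of $G$, and we discard them. We may assume that $|G|/M$ exceeds a large constant, so most of $G$ survives. Each $(a,b)$ now extends to $O(1)$ points of $G$. In particular, $|G|\lesssim N^2\leq NM$.

For each $c\in C$, the real solutions of $f(x,y,c)=0$ can be split into $O(1)$ points and arcs, with $x$ and $y$ weakly monotone along each arc. List the points of $G$ on an arc in order as $P_1,\ldots,P_m$. For each $i\leq m-s$, choose $i'\in\{i+1,\ldots,i+s\}$ so that $(P_i,P_{i'})$ is not bad. In total we obtain $|G|-O(M)\gtrsim|G|$ pairs.

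Number the elements of $A$ and of $B$ in increasing order. The \emph{gap} of a pair $((a,b,c),(a',b',c))$ is the distance between the numbers of $a$ and $a'$, plus the distance between the numbers of $b$ and $b'$. By monotonicity, the gaps on one arc sum to at most $2sN$. The sum of all the gaps is $O(NM)$, so at least half of the pairs have gap $O(NM/|G|)$. These pairs use $O(N^2M/|G|)$ values of $(a,a')$ and of $(b,b')$. A constant fraction of them lie on one component of $\mathcal V$, and we let $E_0$ be the image of these under $(u,v)$.
\end{proof}

\begin{prop}\label{technical}
Let $G\subset(A\times B\times C)\cap Z(f)$, and let $\delta$ be a derivation of $\CC$. At least one of the following holds.
\begin{itemize}
\item[(i)] $|G|\lesssim N^{10/9}M^{5/9}+M$.
\item[(ii)] $\delta$ has a lift $D$ for $f$. Moreover, if $Dx=Dy=0$, then $\delta a=\delta b=0$ for some $(a,b,c)\in G$ at which $f_z\neq0$.
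\end{itemize}
\end{prop}

\begin{proof}
We may assume that Lemma \ref{proximity} produces a set $E_0$. Pruning gives a $k$-rich set $E\subset E_0$ with $k\gtrsim|G|^2/(N^2M)$. Apply Proposition \ref{dichotomy}. In its first case,
\[
\Big(\frac{|G|^2}{N^2M}\Big)^4\lesssim\frac{N^2M}{|G|},
\]
so $|G|^9\lesssim N^{10}M^5$ and we are done.

In its second case, suppose first that $\Pi_1(x,x',T)$ involves $x'$. Since $\Pi_1$ is irreducible, its coefficients as a polynomial in $x'$ have no common factor, so they have $O(1)$ common zeros $(x,T)$. Thus for all but $O(1)$ elements $a\in A$, the equation $\Pi_1(a,a',\delta a)=0$ has $O(1)$ solutions $a'$. It follows that $|u(E')|\lesssim N$. Corollary \ref{ST} gives $k^3\lesssim N$, and hence
\[
|G|\lesssim N^{7/6}M^{1/2}\leq N^{10/9}M^{5/9}.
\]
The same argument applies to $\Pi_2,\Pi_3,\Pi_4$.

We may therefore assume that $Dx,Dx',Dy,Dy'$ are algebraic over $\CC(x)$, $\CC(x')$, $\CC(y)$, $\CC(y')$, respectively. The field on which $D$ acts is also an algebraic closure of the function field of our component of $\mathcal V$, so it contains $z$. Applying $D$ to $f(x,y,z)=0$ and to $f(x',y',z)=0$ shows that $Dz$ is algebraic over both $\CC(x,z)$ and $\CC(x',z)$. Since $x,x',z$ are algebraically independent, $Dz$ is algebraic over $\CC(z)$. The restriction of $D$ to the algebraic closure of $\CC(x,y,z)$ is now a lift for $f$. If $Dx=Dy=0$, then $\Pi_1$ and $\Pi_3$ are constant multiples of $T$, which gives the last assertion.
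\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
If $f$ is not arithmetic, then it is not special, and by Lemma \ref{liftArith} some derivation has no lift. Proposition \ref{technical} gives \eqref{mainBd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algThm}]
Special polynomials have infinitesimal symmetries, so $f$ is not special. Let $G$ consist of the points of $(A\times B\times C)\cap Z(f)$ outside $\overline\QQ^3$. The derivations that kill a given transcendental number form a proper subspace of the space of all derivations. So we can choose $\delta$ that kills no transcendental element of $A\cup B$.

Suppose that Item (ii) of Proposition \ref{technical} holds. Since $f^\delta=0$, we have $f_xDx+f_yDy+f_zDz=0$. As $f$ has no infinitesimal symmetry, $Dx=Dy=0$. Hence some $(a,b,c)\in G$ has $a,b\in\overline\QQ$ and $f_z(a,b,c)\neq0$. But then $c\in\overline\QQ$, a contradiction. So Item (i) holds.
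\end{proof}

\section{Finding derivations that do not lift}\label{secApp}
By Proposition \ref{technical}, the bound \eqref{mainBd} holds for a non-special $f$ as soon as one derivation has no lift. The proof of Theorem \ref{incThm} shows that Item (A) of that theorem holds under the same condition. We now verify this condition for the problems in Section \ref{appSec}. The polynomials in the first two problems are known not to be special \cite{ER,ES}.

\paragraph{Two lines.} Here $f=x^2+y^2-2\lambda xy-z$, where $\lambda$ is the cosine of the angle. Choose $\delta$ with $\delta\lambda=1$. A lift would give algebraic functions $\alpha,\beta,\gamma$ with
\[
\gamma(x^2+y^2-2\lambda xy)=-2xy+2(x-\lambda y)\alpha(x)+2(y-\lambda x)\beta(y).
\]
Replace $(x,y)$ by $(sx,sy)$, continue analytically to large $s$, and expand the three functions in Puiseux series at infinity. Let $\alpha_1,\beta_1,\gamma_1$ be the coefficients of their linear terms. The coefficient of $s^2$ gives
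\[
\gamma_1\cdot(x^2+y^2-2\lambda xy)=2\alpha_1x^2+2\beta_1y^2-2\big(1+\lambda(\alpha_1+\beta_1)\big)xy.
\]
The square terms force $\alpha_1+\beta_1=\gamma_1$, and then the $xy$ terms disagree. So there is no lift, and \eqref{mainBd} gives $\Omega(n^{8/5})$ distances.

\paragraph{Three points.} Let $p_1,p_2,p_3$ be the vertices. For $q\in\CC^2$ write $|q|^2=q_1^2+q_2^2$ and $x_i=|q-p_i|^2$. The map $q\mapsto(x_1,x_2,x_3)$ identifies $\CC^2$ with a quadric $Z(f)$. Suppose that $\delta$ has a lift $D$. Averaging its conjugates over $\CC(q)$, we may assume that $D$ preserves $\CC(q)$. Since a generic level set of $x_i$ is irreducible, we then have $Dx_i=\alpha_i(x_i)$ for rational functions $\alpha_i$.

Let $\beta_i(q)$ be the barycentric coordinates, so that $\sum\beta_i=1$ and $\sum\beta_ip_i=q$. From $Dx_i=2(q-p_i)\cdot(Dq-\delta p_i)$ we obtain
\begin{equation}\label{bary}
\sum_i\beta_i(q)\,\alpha_i(x_i)=-2\sum_i\beta_i(q)\,(q-p_i)\cdot\delta p_i.
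\end{equation}
A level set of $x_i$ has no component in common with the line $\beta_i=0$, or with a level set of $x_j$ for $j\neq i$. So a pole of $\alpha_i$ could not cancel in \eqref{bary}, and the $\alpha_i$ are polynomials.

Suppose their largest degree is $m\geq1$. The terms of degree $2m+1$ in \eqref{bary} show that all three have the same coefficient $c\neq0$ in degree $m$. The part of degree $2m$ on the left is then $c(1-2m)|q|^{2m}$, so $m=1$. Whether or not the $\alpha_i$ are constant, the quadratic part of the left side is therefore a multiple of $|q|^2$.

The quadratic part of the right side is $-2q\cdot Sq$, where $S$ is the linear map with $S(p_i-p_j)=\delta(p_i-p_j)$. Hence $\delta|p_i-p_j|^2=\rho|p_i-p_j|^2$ with $\rho$ independent of $i,j$, and $\delta$ kills every ratio of side lengths. If one of these ratios is transcendental, then some derivation has no lift. A set of $n$ points with $N$ distinct distances to the vertices thus satisfies $n\lesssim N^{5/3}$.

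\paragraph{The sphere.} A transcendental distance corresponds to the relation $p\cdot q=\lambda$, with $\lambda$ transcendental. Its solutions on the complex sphere form a single orbit of $SO_3(\CC)$, so in stereographic coordinates it is defined by an irreducible polynomial $F$ of bounded degree. We have $J\neq0$ at every real solution, because as $q$ rotates about $p$, the tangent at $p$ to the circle centered at $q$ turns with non-zero speed.

Choose $\delta$ with $\delta\lambda=1$. A lift would give germs of tangent vector fields $\xi(p),\eta(q)$ with $\xi\cdot q+p\cdot\eta=1$ on the relation. Consider the space of all pairs of germs for which $\xi\cdot q+p\cdot\eta$ is constant on the relation. It is finite dimensional by Lemma \ref{algebraic}. The Lie algebra $\mathfrak{so}_3(\CC)$ acts on it by Lie derivatives, and maps it into the hyperplane where the constant is zero. By complete reducibility, there is an invariant pair with a non-zero constant. But an invariant vector field is fixed by the rotations about each point, so it vanishes. Hence $\delta$ has no lift, and the distance occurs $O(n^{5/4})$ times.

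\paragraph{Generic polynomials.} Finally, we check that a polynomial $f$ of degree $d\geq5$ with algebraically independent coefficients is not arithmetic. Suppose it is locally equivalent to $f_0\in\overline\QQ[x,y,z]$. Choose a point $(x_0,y_0,z_0)$ of the open set in Definition \ref{defArith}, with $x_0,y_0\in\overline\QQ$, such that both surfaces are smooth graphs over the first two coordinates near this point and its image. Write $Z(f)$ as $z=\phi(x,y)$ there.

The Taylor coefficients of $\phi$ of order at most $d$ are rational functions of $(f,z_0)$, which is a generic point of an irreducible variety over $\overline\QQ$. These functions take arbitrary values on the polynomials $h(x,y)-z$, so the $\binom{d+2}2$ coefficients are algebraically independent. On the other hand, they are algebraic over the field generated by $z_0$ and the Taylor coefficients of order at most $d$ of $\phi_1,\phi_2,\phi_3$. This gives $\binom{d+2}2\leq3d+4$, which is false for $d\geq5$.

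\end{document}
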